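\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{condition}{Condition}
\newenvironment{proofoutline}{\noindent\emph{Proof Sketch. }}{\hfill$\square$\medskip}

\newcommand{\A}{\mathbf{A}}\newcommand{\B}{\mathbf{B}}\newcommand{\D}{\mathbf{D}}
\newcommand{\E}{\mathbf{E}}\newcommand{\bH}{\mathbf{H}}\newcommand{\I}{\mathbf{I}}
\newcommand{\bL}{\mathbf{L}}\newcommand{\bO}{\mathbf{O}}\newcommand{\bP}{\mathbf{P}}
\newcommand{\Q}{\mathbf{Q}}\newcommand{\bR}{\mathbf{R}}\newcommand{\U}{\mathbf{U}}
\newcommand{\V}{\mathbf{V}}\newcommand{\W}{\mathbf{W}}\newcommand{\X}{\mathbf{X}}
\newcommand{\Y}{\mathbf{Y}}\newcommand{\Z}{\mathbf{Z}}\newcommand{\0}{\mathbf{0}}
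\newcommand{\bSig}{\mathbf{\Sigma}}\newcommand{\bPi}{\mathbf{\Pi}}
\newcommand{\ba}{\mathbf{a}}\newcommand{\bb}{\mathbf{b}}\newcommand{\bg}{\mathbf{g}}
\newcommand{\bp}{\mathbf{p}}\newcommand{\bq}{\mathbf{q}}\newcommand{\bs}{\mathbf{s}}
\newcommand{\bt}{\mathbf{t}}\newcommand{\bz}{\mathbf{z}}
\newcommand{\cF}{\mathcal{F}}\newcommand{\cH}{\mathcal{H}}\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}\newcommand{\cO}{\mathcal{O}}\newcommand{\cP}{\mathcal{P}}
\newcommand{\R}{\mathbb{R}}\newcommand{\Ex}{\mathbb{E}}
\newcommand{\rank}{\textup{\textsf{rank}}}\newcommand{\tr}{\textup{\textsf{tr}}}
\newcommand{\diag}{\textup{\textsf{Diag}}}\newcommand{\sign}{\textup{\textsf{sign}}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\title{Universal Matrix Completion and Robust PCA\\ via Rescaled Convex Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
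\maketitle

\begin{abstract}
The standard guarantees for exact matrix completion rest on two hypotheses: the hidden matrix is incoherent, and its entries are sampled at random, independently of it. This work removes both at once. We show that a single set of $\cO(n\frac r\epsilon\log^2\frac{2r}\epsilon)$ positions, drawn at random once and then fixed, determines \emph{every} real $n\times n$ matrix of rank at most $r$ outside $\epsilon n$ rows and $\epsilon n$ columns. A deterministic polynomial-time algorithm recovers the matrix there to any desired precision. The same holds for every expander whose normalized second singular value is at most $c\epsilon/r$, where $c>0$ is an absolute constant.

The algorithm also solves robust Principal Component Analysis (PCA) on these patterns. An adversary may replace a $c\epsilon^2/r$ fraction of the observations by arbitrary values, and bounded noise on the others is amplified by only a constant factor. Exceptional rows and columns are unavoidable. Our conditions on expansion and corruption are optimal up to constants, and the number of observations is optimal up to the squared logarithm. The results follow from one non-convex objective, which learns a scale for each row and column, and whose approximate stationary points we show to be correct.
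\end{abstract}

\section{Introduction}
Recovering a low-rank matrix from partial or corrupted entries is a central problem in optimization, machine learning, and theoretical computer science. Its two basic forms are matrix completion~\cite{CR09,CT10} and robust PCA~\cite{CLMW11}. Both are non-convex. Balcan, Liang, Woodruff, and Zhang~\cite{BLWZ17} showed that such problems have no duality gap when a dual certificate exists, and they constructed one for incoherent matrices and random samples. Under these two hypotheses, the sample complexity of matrix completion is now settled: nuclear norm minimization recovers a $\mu$-incoherent matrix from the optimal $\cO(\mu rn\log n)$ entries~\cite{Che15,DC20,Har26,YCT26}.

Neither hypothesis is under the user's control. Rows and columns may have very different scales, and the matrix may depend on which entries are observed. Some structure in the pattern is needed, since the problem is NP-hard when both the pattern and the matrix are arbitrary~\cite{Pee96,HMRW14,CH25,FMW26}. This does not tell us whether \emph{randomness} is needed. In compressed sensing it is not: one fixed measurement matrix recovers all sparse vectors~\cite{CT06}. We call a guarantee of this kind \emph{universal}, and we ask for its analogue in matrix completion.

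One line of work fixes the pattern to be an expander. It obtains either approximate recovery, with an error proportional to a norm of the whole matrix~\cite{HSS14,LS13,FNP21}, or exact recovery under incoherence and a further condition linking the matrix to the pattern~\cite{BJ14}. Another line of work drops incoherence. Kelner et al.~\cite{KLL23} recover $99\%$ of the rows and columns of an arbitrary low-rank matrix. Their algorithm draws fresh random samples in each iteration, so its guarantee holds for one matrix at a time, and its sample size grows with the precision.

A universal guarantee must give up some rows and columns, since a matrix with one non-zero entry can always be hidden in an unobserved position. We show that nothing else has to be given up.

\subsection{Our Results}
We work with square matrices. The pattern $\Omega\subseteq[n]\times[n]$ is fixed first. The matrix, the corruptions, and the noise are chosen afterwards, with full knowledge of $\Omega$ and of the algorithm. Our only assumption on $\Omega$ is a deterministic inequality that we call $\lambda$-mixing (Definition~\ref{def:mixing}).

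\head{Theorem~\ref{thm:main} (Universal Recovery. Informal).}
\emph{Let $\Omega$ be $\lambda$-mixing and let $\X^*\in\R^{n\times n}$ be any matrix of rank at most $r$. Suppose that all but a $\rho$ fraction of the entries in $\Omega$ are observed with error at most $\nu$, and that the others are arbitrary. A deterministic polynomial-time algorithm recovers $\X^*$ with root-mean-square error $\cO(\nu)$ outside an}
\[
\epsilon=\cO\big(r\lambda+\sqrt{r\rho}\,\big)
\]
\emph{fraction of the rows and columns.}

\medskip
The precision $\nu$ enters only the running time, and only through its bit length. In particular, an integer matrix is recovered exactly outside the exceptional rows and columns. Two standard families of patterns are mixing.

\head{Theorem~\ref{thm:mc} (Matrix Completion. Informal).}
\emph{With high probability, a random set of $\cO(n\frac r\epsilon\log^2\frac{2r}{\epsilon})$ positions allows all matrices of rank at most $r$ to be recovered outside $\epsilon n$ rows and columns. So does every expander with normalized second singular value at most $c\epsilon/r$. The latter gives explicit patterns with $\cO(nr^2/\epsilon^2)$ positions.}

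\head{Theorem~\ref{thm:rpca} (Robust PCA. Informal).}
\emph{On these patterns, and on the fully observed matrix, the guarantee survives arbitrary changes to any $c\epsilon^2/r$ fraction of the observations.}

\head{Theorem~\ref{thm:lower} (Lower Bounds. Informal).}
\emph{Regardless of running time, universal recovery needs $\Omega(nr/\epsilon)$ positions. It fails on some expanders with $\lambda=\cO(\epsilon/r)$, and it fails on every pattern once $\rho\ge100\epsilon^2/r$.}

\begin{table}[t]
\centering\small
\caption{Polynomial-time guarantees for matrix completion, with $\epsilon$ constant. The guarantees in the first three rows hold for each matrix separately. Those in the last four hold for all admissible matrices at once.}
\label{tab:compare}
\medskip
\begin{tabular}{c|cccc}
\hline
Work & Pattern & Assumption on $\X^*$ & Observations & Recovery\\
\hline\hline
\cite{BLWZ17} & random & incoherent & $\cO(\kappa^2\mu rn\log n\log_{2\kappa}n)$ & exact, everywhere\\
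\cite{Har26,YCT26} & random & incoherent & $\cO(\mu rn\log n)$ & exact, everywhere\\
\cite{KLL23} & random & none & $\widetilde\cO(nr^{1+o(1)})$ & $99\%$ of rows, columns\\
\hline
\cite{HSS14} & expander & bounded & $\cO(nr^2)$ & approximate\\
\cite{BJ14} & expander & incoherent and more & $\cO(\mu^2r^2n)$ & exact, everywhere\\
\hline
Ours & expander & none & $\cO(nr^2)$ & $99\%$ of rows, columns\\
Ours & random, fixed & none & $\cO(nr\log^2(2r))$ & $99\%$ of rows, columns\\
\hline
\end{tabular}
\end{table}

\medskip
Table~\ref{tab:compare} compares these results with prior work; there $\kappa$ is the condition number, and $\widetilde\cO$ hides logarithms of the dimension and the precision. To our knowledge, ours is the first polynomial-time algorithm that recovers arbitrary low-rank matrices to arbitrary precision from a fixed expander or a fixed uniform sample.

The results have three limitations. The algorithm does not identify the exceptional rows and columns, which the hidden-entry example shows to be impossible in general. Our explicit patterns are quadratic in $r$, and an explicit pattern of nearly linear size remains open. Finally, we have not optimized the degree of the running time or the constants, which are very large.

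\subsection{Our Techniques}
\head{Rescaling in Place of Incoherence.}
Multiplying rows and columns by scalars changes neither the rank nor the pattern, but it does change the coherence. We therefore optimize over an estimate $\Y$ together with a weight for each row and column. The objective is the log-determinant surrogate for rank~\cite{FHB03} of the rescaled estimate, plus a logarithmic penalty on its residuals~\cite{CWB08}, plus a price for each weight. When the weights are stationary, no row or column carries much leverage. Thus the \emph{estimate} is incoherent by construction, whatever $\X^*$ may be. Reweighting rows to equalize leverage goes back to Forster~\cite{For02}; see also~\cite{CLM15}.

\head{Mixing in Place of Independence.}
The mixing inequality says that a matrix with short factor rows cannot be small on $\Omega$ and large overall. It holds for all such matrices simultaneously, so we may apply it to quantities that depend on $\Omega$. The error $\X^*-\Y$ need not have short factor rows. We show that it acquires them after a few rows and columns are shrunk. This second rescaling is used only in the analysis.

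\head{Patching in Place of a Dual Certificate.}
The data do not determine $\X^*$ everywhere, so we cannot hope to certify it as the unique solution of a convex program. We give a primal argument instead. If the estimate has effective rank much larger than $r$, we overwrite it by $\X^*$ on the rows and columns that were not shrunk. This halves a convex majorant of the objective, so solving one convex program makes progress.

\head{Putting Things Together.}
At an approximate stationary point the effective rank is $\cO(r)$. Every weight above a prescribed floor accounts for a fixed share of this effective rank, so there are few such weights. On the other rows and columns the error is proportional to the square of the floor, which is set by $\nu$. The shrunk rows and columns are chosen anew at each state. Hence losses do not accumulate over iterations, and the number of observations does not depend on the precision.

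\section{Preliminaries}
Bold capitals denote matrices, bold lower-case letters denote vectors, and $\log$ is the natural logarithm. We write $\sigma_1(\Z)\ge\sigma_2(\Z)\ge\cdots$ for singular values, and $\|\cdot\|$, $\|\cdot\|_F$, $\|\cdot\|_*$, $\|\cdot\|_\infty$ for the operator, Frobenius, nuclear, and entrywise maximum norms. For $\cI\subseteq[n]$, $\bPi_\cI$ is the diagonal projection onto the coordinates in $\cI$, and $\cI^c=[n]\setminus\cI$. The map $\cP_\Omega$ sets the entries outside $\Omega$ to zero. The rows of matrices $\bP$ and $\Q$ are $\bp_i$ and $\bq_j$.

We use $\|\bP\Q^T\|_*\le\|\bP\|_F\|\Q\|_F\le\frac12(\|\bP\|_F^2+\|\Q\|_F^2)$. If $\Z=\U\bSig\V^T$ is an SVD, the \emph{balanced factorization} of $\Z$ is $\bP=\U\bSig^{1/2}$, $\Q=\V\bSig^{1/2}$. It satisfies $\|\bP\|_F^2=\|\Q\|_F^2=\|\Z\|_*$. We also use the Eckart--Young--Mirsky theorem: if $\rank(\W)\le k$, then
\begin{equation}\label{eq:mirsky}
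\sum_{l>k}\sigma_l(\Z)\le\|\Z-\W\|_*\qquad\text{and}\qquad\sum_{l>k}\sigma_l(\Z)^2\le\|\Z-\W\|_F^2 .
\end{equation}

\begin{definition}[Mixing]\label{def:mixing}
A non-empty set $\Omega\subseteq[n]\times[n]$ is \emph{$\lambda$-mixing} if the following holds. For every $k$ and all $\bP,\Q\in\R^{n\times k}$ whose rows have norm at most $1$, the matrix $\bR=\bP\Q^T$ obeys
\[
\frac1{n^2}\|\bR\|_F^2\le\frac{2^{14}}{|\Omega|}\|\cP_\Omega\bR\|_F^2+\frac\lambda n\big(\|\bP\|_F^2+\|\Q\|_F^2\big)+\lambda^2 .
\]
\end{definition}
If the rows have squared norm at most $\Gamma$, then applying the definition to $\bP/\sqrt\Gamma$ and $\Q/\sqrt\Gamma$ gives
\begin{equation}\label{eq:mixing}
\|\bR\|_F^2\le\frac{2^{14}n^2}{|\Omega|}\|\cP_\Omega\bR\|_F^2+\lambda n\Gamma\big(\|\bP\|_F^2+\|\Q\|_F^2\big)+(\lambda n\Gamma)^2 .
\end{equation}

\section{Rescaled Log-Determinant Minimization: An Analytical Framework}\label{sec:framework}
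The input consists of a pattern $\Omega$, rational observations $(\D_{ij})_{(i,j)\in\Omega}$, an integer $1\le r\le n$, and rational numbers $\epsilon\in(0,1]$ and $\nu>0$. Real observations may be rounded first, with the rounding error included in $\nu$. We set
\[
\delta=2^{-12},\qquad \xi=2^{-66},\qquad K=\frac{256r}{\epsilon},\qquad \gamma=\frac Kn,\qquad \omega=\frac{K^2}{\xi|\Omega|}.
\]
The \emph{floor} $\eta$ is the least number of the form $2^z$, $z\in\mathbb Z$, with $\eta^2\ge n\nu/\sqrt{\xi r}$. Our guarantees hold under the following condition.

\begin{condition}\label{cond}
The pattern $\Omega$ is $\lambda$-mixing. There are a matrix $\X^*\in\R^{n\times n}$ of rank at most $r$ and a set $\cF\subseteq\Omega$ with $|\cF|\le\rho|\Omega|$ such that $|\D_{ij}-\X^*_{ij}|\le\nu$ on $\Omega\setminus\cF$. Moreover, $\lambda K\le\xi$ and $\rho K^2\le\xi^2r$.
\end{condition}
The last two inequalities hold if $\lambda\le c\epsilon/r$ and $\rho\le c\epsilon^2/r$, for a small enough absolute constant $c>0$.

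\subsection{The Objective and the Algorithm}
A \emph{state} is a triple $(\Y,\ba,\bb)$ with $\Y\in\R^{n\times n}$ and weights $\ba,\bb\in[\eta,\infty)^n$. Given the weights, the rescaling of a matrix $\W$ and its residuals on $\Omega$ are
\[
\overline\W=\diag(\ba)^{-1}\,\W\,\diag(\bb)^{-1},\qquad e_{ij}(\W)=\frac{\max\{|\D_{ij}-\W_{ij}|-\nu,\,0\}}{a_ib_j}.
\]
We minimize the non-convex function
\[
\Psi(\Y,\ba,\bb)=\sum_{l=1}^n\log\big(1+\sigma_l(\overline\Y)\big)+\omega\sum_{(i,j)\in\Omega}\log\Big(1+\frac{e_{ij}(\Y)}\gamma\Big)+\gamma\sum_{i=1}^n\log(a_ib_i).
\]
Let $\overline\Y=\U\bSig\V^T$ be a full SVD, with singular values $\sigma_l$. Put $x_{ij}=e_{ij}(\Y)/(\gamma+e_{ij}(\Y))$ on $\Omega$, and $x_{ij}=0$ elsewhere. The \emph{loads} of row $i$ and column $j$ are
\[
u_i=\sum_l\frac{\sigma_l}{1+\sigma_l}\U_{il}^2+\omega\sum_jx_{ij},\qquad v_j=\sum_l\frac{\sigma_l}{1+\sigma_l}\V_{jl}^2+\omega\sum_ix_{ij}.
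\]
The \emph{total load} is $\tau=\sum_iu_i=\sum_jv_j$. It plays the role of an effective rank. Finally, let
\[
\A=\U(\I+\bSig)^{-1/2}\U^T,\qquad \B=\V(\I+\bSig)^{-1/2}\V^T,
\]
\[
G(\Y')=\|\A\overline{\Y'}\B\|_*+\omega\sum_{(i,j)\in\Omega}\frac{e_{ij}(\Y')}{\gamma+e_{ij}(\Y)}.
\]
The function $G$ is convex, and $G(\Y)=\tau$. Minimizing $G$ is a weighted version of the usual nuclear norm plus $\ell_1$ program.

\begin{lemma}[Descent]\label{lem:descent}
At any state the following hold.
\begin{enumerate}
\item[(a)] $\Psi(\Y',\ba,\bb)\le\Psi(\Y,\ba,\bb)+G(\Y')-\tau$ for every $\Y'$.
\item[(b)] Dividing $a_i$ by $t>0$ increases $\Psi$ by at most $\frac{t^2-1}2u_i-\gamma\log t$. The same holds for $b_j$ with $v_j$ in place of $u_i$.
\end{enumerate}
\end{lemma}
The proof, in Appendix~\ref{app:descent}, uses the concavity of the log-determinant. The lemma suggests the following algorithm.

\head{Algorithm.}
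Let $a_0$ be the least power of two with $a_0\ge\eta$ and $\gamma a_0^2\ge\max_\Omega|\D_{ij}|$. Start with $\Y=\0$ and all weights equal to $a_0$. In each iteration, compute the loads to within $\gamma/100$ and $\tau$ to within $1$. Then apply the first rule that fits the computed values.
\begin{enumerate}
\item If some row or column has load above $3\gamma$, double its weight.
\item If some row or column has load below $\gamma/3$ and weight above $\eta$, halve its weight.
\item If $\tau>50r$, replace $\Y$ by a matrix $\Y'$ with $G(\Y')\le\min G+1$.
\item Otherwise, stop and output $\Y$.
\end{enumerate}

\subsection{Universal Recovery}
We begin with a fact about arbitrary matrices. Shrinking a few rows and columns makes the balanced factorization flat.

\begin{lemma}[Flattening]\label{lem:flat}
Let $\bL\in\R^{n\times n}$ and $m,T>0$. There are $\bs,\bt\in(0,1]^n$, each with at most $m$ entries below $1$, such that the following holds for $\bL'=\diag(\bs)\bL\,\diag(\bt)$. Every row of both factors in the balanced factorization of $\bL'$ has squared norm at most $(T+\|\bL'\|_*)/m$.
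\end{lemma}
\begin{proof}
Minimize $m\log(T+\|\bL'\|_*)-\sum_i\log(s_it_i)$ over $\bs,\bt\in(0,1]^n$. This function is continuous and tends to infinity as any coordinate tends to $0$, so a minimizer exists. At the minimizer, let $\bL'=\bP\Q^T$ be balanced and let $N=T+\|\bL'\|_*$.

Multiplying $s_i$ by $z$ multiplies $\bp_i$ by $z$. The new nuclear norm is therefore at most $\|\bL'\|_*+\frac{z^2-1}2\|\bp_i\|_2^2$. By minimality,
\[
f(z)=m\log\Big(N+\frac{z^2-1}2\|\bp_i\|_2^2\Big)-\log z
\]
satisfies $f(z)\ge f(1)$ for $0<z\le1/s_i$. Hence $f'(1)=m\|\bp_i\|_2^2/N-1\le0$, with equality if $s_i<1$. Since $\sum_i\|\bp_i\|_2^2\le N$, equality holds for at most $m$ indices. The argument for $\bt$ and $\Q$ is the same.
\end{proof}

The next two lemmas are the core of the analysis. In both, we assume Condition~\ref{cond}, we consider a state whose loads are all at most $4\gamma$, and $T$ is any number with $T\ge\max\{\tau,40r\}$.

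\begin{lemma}[Closeness on a Large Block]\label{lem:close}
There are $\cI,\cJ\subseteq[n]$ with $|\cI^c|,|\cJ^c|\le\delta T/\gamma$ such that $\bR=\bPi_\cI(\overline{\X^*}-\overline\Y)\bPi_\cJ$ obeys
\[
\|\bR\|_F\le\sqrt{\delta T}\qquad\text{and}\qquad\|\bR\|_\infty\le45\gamma/\delta .
\]
\end{lemma}
\begin{proofoutline}
Split $\overline\Y$ into a head $\Y_1$ and a tail $\Y_2$ at singular value $1$. The load bound gives the tail short factor rows. The matrix $\overline{\X^*}-\Y_1$ has rank $\cO(T)$, and we flatten it. Mixing then bounds the Frobenius norm of the flattened matrix in terms of its nuclear norm, while low rank gives a bound in the opposite direction. Together they bound both norms. See Appendix~\ref{app:close}.
\end{proofoutline}

\begin{lemma}[Patching]\label{lem:patch}
Let $\cI,\cJ$ be as in Lemma~\ref{lem:close}. Let $\Y'$ equal $\X^*$ on $\cI\times\cJ$ and $\Y$ elsewhere. Then $G(\Y')\le T/2$.
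\end{lemma}
\begin{proofoutline}
On $\cI\times\cJ$ the matrix $\overline\Y$ is close to rank $r$, and the other rows and columns carry little load. So the head has rank at most $r+\cO(\delta T)$. It follows that $\A\overline{\Y'}\B$ has $\cO(r+\delta T)$ singular values of bounded average size, and that the rest have a small sum. The patch also removes all residuals on $\cI\times\cJ$ outside $\cF$. See Appendix~\ref{app:patch}.
\end{proofoutline}

These lemmas lead to our main theorem.

\begin{theorem}[Universal Recovery]\label{thm:main}
There are absolute constants $c,C>0$ with the following property. Let $\Omega$ be $\lambda$-mixing, let $\rank(\X^*)\le r$, and let $|\D_{ij}-\X^*_{ij}|\le\nu$ for all but at most $\rho|\Omega|$ pairs $(i,j)\in\Omega$. Suppose that
\[
\lambda\le c\epsilon/r\qquad\text{and}\qquad\rho\le c\epsilon^2/r .
\]
Then the algorithm stops in time polynomial in $n$, $1/\epsilon$, and the bit length of its input. There are sets $\cI,\cJ\subseteq[n]$ of size at least $(1-\epsilon)n$ on which its output obeys
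\begin{equation}\label{eq:guarantee}
\|\bPi_\cI(\Y-\X^*)\bPi_\cJ\|_F\le Cn\nu\qquad\text{and}\qquad\|\bPi_\cI(\Y-\X^*)\bPi_\cJ\|_\infty\le\frac{C\sqrt r}{\epsilon}\,\nu .
\end{equation}
\end{theorem}
\begin{proof}
Condition~\ref{cond} holds for small enough $c$. We first show that each of Rules 1--3 decreases $\Psi$.

Under Rule 1 the true load is at least $2.99\gamma$. Lemma~\ref{lem:descent}(b) with $t=1/2$ bounds the change in $\Psi$ by $(-\frac38\cdot2.99+\log2)\gamma<-\gamma/6$. Under Rule 2 the true load is at most $0.344\gamma$. Taking $t=2$ bounds the change by $(\frac32\cdot0.344-\log2)\gamma<-\gamma/6$. Weights remain powers of two, so they never fall below $\eta$.

Under Rule 3 all loads are at most $4\gamma$, and $\tau\ge49r$. Lemma~\ref{lem:patch} with $T=\tau$ gives $\min G\le\tau/2$. By Lemma~\ref{lem:descent}(a), $\Psi$ decreases by at least $\tau/2-1\ge1$. Lemma~\ref{lem:time} below turns these decreases into the bound on the running time.

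When the algorithm stops, all loads are at most $4\gamma$, and $\tau\le51r$. Moreover, every row or column with weight above $\eta$ has load at least $\gamma/4$. Put $T=51r$. At most $4T/\gamma$ rows and $4T/\gamma$ columns have weight above $\eta$. Remove them from the sets given by Lemma~\ref{lem:close}, and call the remaining sets $\cI$ and $\cJ$. Each of them misses at most $5T/\gamma=255rn/K\le\epsilon n$ indices.

On $\cI\times\cJ$ we have $\X^*-\Y=\eta^2\bR$, and $\eta^2\le4n\nu/\sqrt{\xi r}$. The two norms in \eqref{eq:guarantee} are therefore at most $\eta^2\sqrt{\delta T}=\cO(n\nu)$ and $45\eta^2\gamma/\delta=\cO(\nu\sqrt r/\epsilon)$.
\end{proof}

The last two paragraphs of the proof use only the stopping conditions, and not the path by which the state was reached. So every state that is approximately stationary in this sense is correct.

If the uncorrupted observations are exact, then $\nu$ is a free parameter. When $\X^*$ has integer entries, taking $\nu=1/\lceil3Cr/\epsilon\rceil$ and rounding the output recovers $\X^*$ exactly on $\cI\times\cJ$.

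\section{Matrix Completion}
To apply the framework, we need mixing patterns. We call $\Omega$ a \emph{$\lambda$-expander} if, for some $d\ge1$, it has exactly $d$ positions in every row and column, and its $0/1$ indicator matrix has second singular value at most $\lambda d$.

\begin{lemma}[Expanders]\label{lem:expander}
Every $\lambda$-expander is $\lambda$-mixing.
\end{lemma}
\begin{proof}
Let $\W$ be the indicator matrix divided by $|\Omega|=dn$, minus the matrix with all entries $1/n^2$. Then $\|\W\|\le\lambda/n$. Let $\bP,\Q,\bR$ be as in Definition~\ref{def:mixing}, and put $\Z_{ij}=\bR_{ij}^2=\langle\bp_i\otimes\bp_i,\bq_j\otimes\bq_j\rangle$. Then
\[
\|\Z\|_*\le\frac12\Big(\sum_i\|\bp_i\|_2^4+\sum_j\|\bq_j\|_2^4\Big)\le\|\bP\|_F^2+\|\Q\|_F^2 .
\]
Therefore
\[
\frac1{n^2}\|\bR\|_F^2-\frac1{|\Omega|}\|\cP_\Omega\bR\|_F^2=-\langle\W,\Z\rangle\le\frac\lambda n\big(\|\bP\|_F^2+\|\Q\|_F^2\big).\qedhere
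\]
\end{proof}

For a sparse graph of degree $d$, this lemma gives at best $\lambda$ of order $1/\sqrt d$. Random patterns mix almost quadratically better than their spectrum indicates.

\begin{lemma}[Random Patterns]\label{lem:random}
Let $3\le d\le n$, and include each position in $\Omega$ independently with probability $d/n$. With probability $1-\cO(n^{-10})$, we have $|\Omega|\le2dn$ and $\Omega$ is $\lambda$-mixing with $\lambda=\cO((\log^2d)/d)$.
\end{lemma}
\begin{proofoutline}
At each scale $\theta$, we encode a factor row $\bp_i$ by $\cO(\|\bp_i\|_2^2\,\theta^{-2}\log d)$ random signs. These signs approximately locate the entries of $\bR$ that exceed $\theta$. A union bound weighted by the length of the encoding shows that $\Omega$ meets every encoded set about as often as it should. We then sum over scales. See Appendix~\ref{app:random}.
\end{proofoutline}

\begin{theorem}[Universal Matrix Completion]\label{thm:mc}
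There are absolute constants $c,C'>0$ such that the following patterns are $(c\epsilon/r)$-mixing, where $c$ is the constant of Theorem~\ref{thm:main}:
\begin{enumerate}
\item[(a)] with probability $1-\cO(n^{-10})$, the pattern that includes each position independently with probability $\min\{1,d/n\}$, where $d=C'\frac r\epsilon\log^2\frac{2r}\epsilon$;
\item[(b)] every $(c\epsilon/r)$-expander.
\end{enumerate}
On any one such pattern, the algorithm achieves \eqref{eq:guarantee} simultaneously for all matrices $\X^*$ of rank at most $r$, all $\nu>0$, and all observations within $\nu$ of $\X^*$.
\end{theorem}
\begin{proof}
If $d\ge n$, then $\Omega=[n]\times[n]$, which is $0$-mixing. Otherwise Lemma~\ref{lem:random} gives $\lambda\le c\epsilon/r$ when $C'$ is large enough. Part (b) is Lemma~\ref{lem:expander}. Now apply Theorem~\ref{thm:main} with $\rho=0$.
\end{proof}

Ramanujan graphs of degree $d$ are $(2/\sqrt d)$-expanders~\cite{LPS88}. For infinitely many $n$, part (b) thus gives explicit patterns with $\cO(nr^2/\epsilon^2)$ positions.

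\section{Robust Principal Component Analysis}
In robust PCA one observes $\X^*+\mathbf S^*$, where $\mathbf S^*$ is sparse. We allow missing entries and dense noise as well. We assume nothing about the positions, signs, or magnitudes of the non-zero entries of $\mathbf S^*$.

\begin{theorem}[Universal Robust PCA]\label{thm:rpca}
Let $\Omega$ be $[n]\times[n]$ or a pattern from Theorem~\ref{thm:mc}. The algorithm achieves \eqref{eq:guarantee} on every input $\cP_\Omega(\X^*+\mathbf S^*+\E)$ such that $\rank(\X^*)\le r$, $\|\E\|_\infty\le\nu$, and $\mathbf S^*$ has at most $c\epsilon^2|\Omega|/r$ non-zero entries in $\Omega$.
\end{theorem}
\begin{proof}
Apply Theorem~\ref{thm:main}, with $\cF$ equal to the support of $\mathbf S^*$ in $\Omega$.
\end{proof}

One block construction shows that the conditions in Theorems~\ref{thm:mc} and~\ref{thm:rpca} cannot be substantially weakened. Say that an output \emph{recovers} $\X^*$ if it is entrywise within $1/3$ of $\X^*$ outside some $\epsilon n$ rows and $\epsilon n$ columns.

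\begin{theorem}[Information-Theoretic Lower Bounds]\label{thm:lower}
Let $\epsilon\le1/20$ and $1\le r\le\epsilon n$, and put $k=\lceil9\epsilon n/r\rceil$. In each of the following cases there are two $0/1$ matrices of rank at most $r$ that can produce the same noiseless observations, although no output recovers both.
\begin{enumerate}
\item[(a)] $\Omega$ is any pattern with $|\Omega|\le nr/(25\epsilon)$, and there are no corruptions.
\item[(b)] $\Omega$ is any pattern, and $100\epsilon^2|\Omega|/r$ observations may be corrupted.
\item[(c)] $k$ divides $n$, $\Omega$ is a suitable $(20\epsilon/r)$-expander, and there are no corruptions.
\end{enumerate}
\end{theorem}
The proof is in Appendix~\ref{app:lower}.

\section{Computational Aspects}
\head{Computational Efficiency.}
The weights may range over exponentially many orders of magnitude, but the objective sees only their logarithms. This keeps both the number of iterations and the size of all numbers polynomial.

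\begin{lemma}[Running Time]\label{lem:time}
Under Condition~\ref{cond}, the algorithm can be implemented deterministically in time polynomial in $n$, $1/\epsilon$, and the bit length of the input.
\end{lemma}
\begin{proof}
The quantity $\Psi-2K\log\eta$ is a sum of non-negative terms, namely the terms in the first two sums of $\Psi$, and the terms $\gamma\log(a_i/\eta)$ and $\gamma\log(b_j/\eta)$. Initially it is at most
\[
\Delta=K^2/\xi+2K\log(a_0/\eta).
\]
As shown in the proof of Theorem~\ref{thm:main}, every iteration but the last lowers it by at least $\min\{1,\gamma/6\}$. So the number of iterations is polynomial.

Throughout the run, each non-negative term is at most $\Delta$. Hence all weights lie in $[\eta,\eta e^{\Delta/\gamma}]$, and $1+\|\overline\Y\|\le e^\Delta$. In Rule 3 we have $\tau\le4K$, so any $\Y'$ with $G(\Y')\le\tau$ obeys
\[
\|\overline{\Y'}\|_*\le\|\A^{-1}\|\,\|\B^{-1}\|\,\tau\le4Ke^\Delta .
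\]
Thus the minimizers of $G$ lie in a known ball whose radius has polynomial bit length. The Lipschitz constant of $G$ also has a bound of polynomial bit length that is uniform over the run.

The loads and the values of $G$ are obtained from rational matrices by arithmetic, matrix square roots, and inversion of matrices with eigenvalues at least $1$. They can be computed to any number of bits in polynomial time. The ellipsoid method~\cite{GLS88} therefore minimizes $G$ to within $1/2$ in polynomial time. We round the result to a fixed dyadic grid, with polynomially many bits, fine enough to change $G$ by at most $1/2$. Bit lengths then do not grow from one iteration to the next.
\end{proof}

\head{Relation to Computational Lower Bounds.}
The hardness results of \cite{Pee96,HMRW14,CH25,FMW26} let an adversary choose the pattern, and they ask for a low-rank matrix that fits every observation. Theorem~\ref{thm:main} shows that, once the pattern mixes, no choice of values makes it hard to recover the matrix outside $\epsilon n$ rows and columns.

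\appendix
\section{Other Related Work}
\head{Deterministic Matrix Completion.}
Heiman, Schechtman, and Shraibman~\cite{HSS14} used expander mixing to bound the error of max-norm minimization. Lemma~\ref{lem:expander} is their argument with the row norms retained. Weighted and non-uniform patterns are treated in~\cite{LS13,FNP21}, and Chatterjee~\cite{Cha20} characterizes the dense patterns that permit asymptotic recovery of bounded matrices. At a fixed sampling density, the error bounds in these works do not vanish with the noise. Algebraic methods~\cite{KTT15} describe which entries a fixed pattern determines when the matrix is generic.

\head{Completion without Incoherence.}
The goal of recovering most rows and columns of an arbitrary low-rank matrix is taken from Kelner et al.~\cite{KLL23}, whose algorithm is much faster than ours. Chen et al.~\cite{CBSW15} complete coherent matrices by sampling according to leverage scores, and they also study row and column weights in the nuclear norm.

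\head{Robust PCA.}
Deterministic corruptions were analyzed in~\cite{CSPW11,HKZ11}. For an incoherent matrix, convex programming tolerates corruption of an order $1/(\mu r)$ fraction of every row and column.

\head{Reweighted Surrogates for Rank.}
The log-determinant heuristic and its solution by a sequence of convex programs are due to Fazel, Hindi, and Boyd~\cite{FHB03}; see also~\cite{MF10}. K\"ummerle and Mayrink Verdun~\cite{KM21} prove local convergence of a related method for incoherent matrices and random samples. Our objective differs in its learned row and column weights, which make a global analysis possible. Lemma~\ref{lem:flat} is a nuclear-norm counterpart of the coherence-reducing reweighting of Cohen et al.~\cite{CLM15}.

\head{Uniform Convergence.}
Lemma~\ref{lem:random} is in the spirit of fast-rate bounds for max-norm classes~\cite{SS05,SST10}. Its proof follows the random-projection approach to margin bounds~\cite{AV06}. We need a version that adapts to the individual row norms and has no $\log n$ factor, so we prove it in full.

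\section{Proof of Lemma~\ref{lem:descent}}\label{app:descent}
Write $\phi(\Z)=\sum_l\log(1+\sigma_l(\Z))$. We claim that every factorization $\Z=\bP\Q^T$ obeys
\begin{equation}\label{eq:var}
\phi(\Z)\le\tfrac12\log\det(\I+\bP\bP^T)+\tfrac12\log\det(\I+\Q\Q^T),
\end{equation}
with equality for the balanced factorization. The equality is immediate. For the inequality, take a full SVD $\Z=\U_0\bSig_0\V_0^T$ and put $\bO=\V_0\U_0^T$. Then
\[
e^{\phi(\Z)}=\det(\I+\Z\bO)=\det\big([\,\I\ \ \bP\,]\,[\,\I\ \ \bO^T\Q\,]^T\big).
\]
By the Cauchy--Binet formula and the Cauchy--Schwarz inequality, the square of this determinant is at most $\det(\I+\bP\bP^T)\det(\I+\bO^T\Q\Q^T\bO)$. This proves \eqref{eq:var}.

Now let $\overline\Y=\bP\Q^T$ be balanced, so that $\A^2=(\I+\bP\bP^T)^{-1}$ and $\B^2=(\I+\Q\Q^T)^{-1}$. Concavity of $\log\det$ and \eqref{eq:var} give, for any $\bP'$ and $\Q'$,
\begin{equation}\label{eq:tangent}
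\phi(\bP'\Q'^T)\le\phi(\overline\Y)+\tfrac12\big(\|\A\bP'\|_F^2-\|\A\bP\|_F^2\big)+\tfrac12\big(\|\B\Q'\|_F^2-\|\B\Q\|_F^2\big).
\end{equation}
Concavity of the logarithm gives, for $e,e'\ge0$,
\begin{equation}\label{eq:tangent2}
\log(1+e'/\gamma)-\log(1+e/\gamma)\le\frac{e'-e}{\gamma+e}.
\end{equation}

\medskip\noindent\emph{Proof of (a).}
Choose $\bP',\Q'$ so that $(\A\bP')(\B\Q')^T$ is the balanced factorization of $\A\overline{\Y'}\B$. Then $\bP'\Q'^T=\overline{\Y'}$. Since $\|\A\bP\|_F^2=\|\B\Q\|_F^2=\|\A\overline\Y\B\|_*$, inequality \eqref{eq:tangent} becomes
\[
\phi(\overline{\Y'})\le\phi(\overline\Y)+\|\A\overline{\Y'}\B\|_*-\|\A\overline\Y\B\|_* .
\]
Adding $\omega$ times \eqref{eq:tangent2} for each position in $\Omega$ proves (a).

\medskip\noindent\emph{Proof of (b).}
Dividing $a_i$ by $t$ multiplies $\bp_i$ by $t$ and leaves $\Q$ unchanged. Note that $\bP^T\bP=\bSig$ and $\det(\I+\bP\bP^T)=\det(\I+\bP^T\bP)$. By the matrix determinant lemma, this determinant is multiplied by $1+(t^2-1)\ell_i$, where
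\[
\ell_i=\bp_i^T(\I+\bSig)^{-1}\bp_i=\sum_l\frac{\sigma_l}{1+\sigma_l}\U_{il}^2 .
\]
By \eqref{eq:var}, $\phi$ increases by at most $\frac{t^2-1}2\ell_i$. Each residual in row $i$ is multiplied by $t$. By \eqref{eq:tangent2}, its logarithmic penalty increases by at most $(t-1)x_{ij}\le\frac{t^2-1}2x_{ij}$. The last sum in $\Psi$ changes by $-\gamma\log t$. Adding these three contributions proves (b) for rows, and columns are symmetric.\hfill$\square$

\section{Proof of Lemma~\ref{lem:close}}\label{app:close}
\head{Head and Tail.}
Write $\overline\Y=\Y_1+\Y_2$, where $\Y_1=\U_1\bSig_1\V_1^T$ collects the singular values above $1$. Let $k_1=\rank(\Y_1)$, and let $\Y_2=\bP_2\Q_2^T$ be balanced. We have $1\le\frac{2\sigma}{1+\sigma}$ for $\sigma>1$, and $\sigma^2\le\sigma\le\frac{2\sigma}{1+\sigma}$ for $\sigma\le1$. The assumptions on the loads therefore give
\begin{gather}
k_1\le2T,\qquad \|\Y_2\|\le1,\qquad \|\Y_2\|_F^2\le\|\bP_2\|_F^2=\|\Q_2\|_F^2\le2T,\label{eq:split}\\
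\text{every row of }\U_1,\V_1,\bP_2,\Q_2\text{ has squared norm at most }8\gamma.\label{eq:rows}
\end{gather}

\head{Flattening.}
The matrix $\bL=\overline{\X^*}-\Y_1$ has rank at most $r+2T\le3T$. Apply Lemma~\ref{lem:flat} to it with $m=\delta T/\gamma$. We obtain $\bs$, $\bt$, and a balanced factorization $\bL'=\bP_1\Q_1^T$. Put $N=T+\|\bL'\|_*$ and
\[
\bR'=\diag(\bs)(\overline{\X^*}-\overline\Y)\diag(\bt)=\bL'-\diag(\bs)\Y_2\,\diag(\bt).
\]
Then $\bR'=\bP\Q^T$ with $\bP=[\,\bP_1\ \ \diag(\bs)\bP_2\,]$ and $\Q=[\,\Q_1\ \ {-\diag(\bt)\Q_2}\,]$. Since $N\ge T$, the rows of $\bP$ and $\Q$ have squared norm at most
\[
\frac{\gamma N}{\delta T}+8\gamma\le\Gamma:=\frac{9\gamma N}{\delta T}.
\]
In particular, $\|\bR'\|_\infty\le\Gamma$. We also have $\|\bP\|_F^2+\|\Q\|_F^2\le2\|\bL'\|_*+4T\le4N$ and $n\Gamma=9KN/(\delta T)$.

\head{The Error on $\Omega$.}
Let $(i,j)\in\Omega\setminus\cF$, and write $e_{ij}=e_{ij}(\Y)$. Then $|\X^*_{ij}-\Y_{ij}|\le a_ib_je_{ij}+2\nu$. As $a_ib_j\ge\eta^2$,
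\[
|\bR'_{ij}|\le\min\{\Gamma,e_{ij}\}+2\nu/\eta^2\le2\Gamma x_{ij}+2\sqrt{\xi r}/n .
\]
For the second inequality, note that $e_{ij}\le2\gamma x_{ij}$ if $e_{ij}\le\gamma$, and that $x_{ij}>1/2$ otherwise. Since $x_{ij}\le1$, we get $(\bR'_{ij})^2\le8\Gamma^2x_{ij}+8\xi r/n^2$. On $\cF$ we use $(\bR'_{ij})^2\le\Gamma^2$.

From $\omega\sum x_{ij}\le T$ we have $\frac1{|\Omega|}\sum x_{ij}\le\xi T/K^2$. Condition~\ref{cond} gives $\rho\le\xi T/K^2$. Hence
\[
\frac{n^2}{|\Omega|}\|\cP_\Omega\bR'\|_F^2\le(n\Gamma)^2\,\frac{9\xi T}{K^2}+8\xi r\le\frac{737\,\xi N^2}{\delta^2T}.
\]

\head{The Error Everywhere.}
Since $\lambda K\le\xi$, we have $\lambda n\Gamma\le9\xi N/(\delta T)$. Substituting into \eqref{eq:mixing}, and using $T\ge1$ and $\xi=2^{-30}\delta^3$, we obtain
\begin{equation}\label{eq:frob}
\|\bR'\|_F^2\le\big(2^{14}\cdot737+36+81\big)\frac{\xi N^2}{\delta^2T}\le\frac{2^{24}\xi N^2}{\delta^2T}=\frac{\delta N^2}{64T}.
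\end{equation}
On the other hand, $\rank(\bL')\le3T$. By \eqref{eq:split} and \eqref{eq:frob},
\[
N-T=\|\bL'\|_*\le\sqrt{3T}\,\big(\|\bR'\|_F+\|\Y_2\|_F\big)\le\frac N4+\frac52T .
\]
Thus $N\le5T$. It follows that $\|\bR'\|_F\le\sqrt{\delta T}$ and $\|\bR'\|_\infty\le\Gamma\le45\gamma/\delta$.

Finally, let $\cI=\{i:s_i=1\}$ and $\cJ=\{j:t_j=1\}$. Their complements have size at most $m=\delta T/\gamma$, and $\bR=\bPi_\cI\bR'\bPi_\cJ$. This proves the lemma.\hfill$\square$

\section{Proof of Lemma~\ref{lem:patch}}\label{app:patch}
We keep the notation of Appendix~\ref{app:close}. Note that $\overline{\Y'}=\overline\Y+\bR$. By \eqref{eq:rows} and the bounds on $|\cI^c|$ and $|\cJ^c|$,
\begin{equation}\label{eq:light}
\|\bPi_{\cI^c}\U_1\|_F^2,\quad\|\bPi_{\cJ^c}\V_1\|_F^2,\quad\|\bPi_{\cI^c}\bP_2\|_F^2,\quad\|\bPi_{\cJ^c}\Q_2\|_F^2\quad\le\quad8\delta T .
\end{equation}

\head{The Head Has Small Rank.}
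We show that $k_1\le r+288\delta T$. Put
\[
\E_1=\U_1^T\bPi_{\cI^c}\U_1,\qquad\E_2=\V_1^T\bPi_{\cJ^c}\V_1,\qquad\bH=(\I-\E_1)\bSig_1(\I-\E_2).
\]
Since $\U_1^T\Y_2=\0$ and $\Y_2\V_1=\0$,
\[
\U_1^T\bPi_\cI\overline\Y\bPi_\cJ\V_1=\bH+\U_1^T\bPi_{\cI^c}\Y_2\bPi_{\cJ^c}\V_1 .
\]
The last term has Frobenius norm at most $\sqrt{8\delta T}$, by \eqref{eq:split} and \eqref{eq:light}. Also $\bPi_\cI\overline\Y\bPi_\cJ=\bPi_\cI\overline{\X^*}\bPi_\cJ-\bR$. So $\bH$ is within Frobenius distance $(1+\sqrt8)\sqrt{\delta T}\le4\sqrt{\delta T}$ of a matrix of rank at most $r$. By \eqref{eq:mirsky}, at most $r+256\delta T$ singular values of $\bH$ are $1/4$ or larger.

The matrices $\E_1$ and $\E_2$ are positive semidefinite with trace at most $8\delta T$. For $h=1,2$, let $\mathcal S_h$ be the span of the eigenvectors of $\E_h$ with eigenvalue at most $1/2$. Its codimension is at most $16\delta T$. The vectors $\bz\in\mathcal S_2$ with $\bSig_1(\I-\E_2)\bz\in\mathcal S_1$ form a subspace of codimension at most $32\delta T$. On this subspace $\|\bH\bz\|_2\ge\|\bz\|_2/4$, because $\bSig_1\succeq\I$. So at least $k_1-32\delta T$ singular values of $\bH$ are $1/4$ or larger. The two counts prove the claim.

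\head{The Nuclear Norm Term.}
Decompose $\overline{\Y'}=\W_1+\W_2$, where
\[
\W_1=\Y_1+\bPi_\cI(\overline{\X^*}-\Y_1)\bPi_\cJ,\qquad\W_2=\bPi_{\cI^c}\Y_2+\bPi_\cI\Y_2\bPi_{\cJ^c}.
\]
The rank $k$ of $\W_1$ is at most $r+2k_1\le3r+576\delta T$. By \eqref{eq:split} and \eqref{eq:light}, $\|\W_2\|_*\le2\sqrt{8\delta T}\sqrt{2T}=8\sqrt\delta\,T$. Since $\|\A\|,\|\B\|\le1$, inequality \eqref{eq:mirsky} gives
\[
\sum_{l>k}\sigma_l(\A\overline{\Y'}\B)\le8\sqrt\delta\,T .
\]
The sum of the $k$ largest singular values is subadditive. Since $\A\overline{\Y'}\B=\A\overline\Y\B+\A\bR\B$ and $\|\A\overline\Y\B\|\le1$,
\[
\sum_{l\le k}\sigma_l(\A\overline{\Y'}\B)\le k+\sqrt k\,\|\bR\|_F\le\frac32k+\frac12\delta T .
\]
Therefore $\|\A\overline{\Y'}\B\|_*\le\frac92r+865\delta T+8\sqrt\delta\,T$.

\head{The Residual Term.}
Outside $\cI\times\cJ$ the residuals do not change. Their contribution to $G(\Y')$ is at most
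\[
\sum_{i\in\cI^c}u_i+\sum_{j\in\cJ^c}v_j\le8\delta T .
\]
Inside $\cI\times\cJ$ we have $e_{ij}(\Y')=0$ unless $(i,j)\in\cF$. On $\cF$ we have $e_{ij}(\Y')\le e_{ij}(\Y)+\|\bR\|_\infty$, so $e_{ij}(\Y')/(\gamma+e_{ij}(\Y))\le46/\delta$. The positions in $\cF$ thus contribute at most
\[
\omega\rho|\Omega|\cdot\frac{46}\delta=\frac{46\rho K^2}{\xi\delta}\le\frac{46\xi r}\delta\le\frac r2 .
\]
Adding all terms, and using $r\le T/40$ and $\delta=2^{-12}$, we conclude that
\[
G(\Y')\le5r+873\delta T+8\sqrt\delta\,T\le\Big(\frac18+\frac{873}{4096}+\frac18\Big)T\le\frac T2 .
\]
The proof is complete.\hfill$\square$

\section{Proof of Lemma~\ref{lem:random}}\label{app:random}
Put $p=d/n$ and $h=\lceil512\log d\rceil$. A \emph{level} is a number in $\{1,\frac12,\frac14,\dots\}$ that is at least $1/d$. There are at most $d$ levels.

\head{Sketches.}
Fix a level $\theta$. A \emph{sketch} declares each of the $n$ rows and $n$ columns to be either absent or present. Each present row or column receives a level $\alpha\ge\theta$ and a string of $h\alpha^2/\theta^2$ signs. The \emph{cost} of the sketch is twice the total number of signs.

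Consider a present row $i$ of level $\alpha$ and a present column $j$ of level $\beta$. Truncate their strings to the shorter length, and let $\widehat R_{ij}$ be $\alpha\beta$ times the average product of corresponding signs. The sketch defines the set
\[
\cH=\{(i,j):\ i\text{ and }j\text{ are present and }|\widehat R_{ij}|\ge\theta/2\}.
\]
There are $2^m$ strings of length $m$, and $2^me^{-2m}\le e^{-h}$ for $m\ge h$. So the sum of $e^{-\mathrm{cost}}$ over all sketches at level $\theta$ is at most $(1+de^{-h})^{2n}\le e^{2n/d}$.

For any fixed set $\cH$,
\[
\Ex\,e^{p|\cH|/2-|\cH\cap\Omega|}=e^{p|\cH|/2}\big(1-p(1-e^{-1})\big)^{|\cH|}\le1 .
\]
Apply Markov's inequality and a union bound over levels and sketches. With probability at least $1-n^{-10}$, every sketch at every level obeys
\begin{equation}\label{eq:sketch}
\frac p2|\cH|\le|\cH\cap\Omega|+\mathrm{cost}+\frac{2n}d+11\log n .
\end{equation}
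By the Chernoff bound, $0<|\Omega|\le2dn$ with probability $1-\cO(n^{-10})$. Fix any $\Omega$ with both properties. We show that it is mixing.

\head{Sketching a Factorization.}
Let $\bP,\Q,\bR$ be as in Definition~\ref{def:mixing}, and put $S=\|\bP\|_F^2+\|\Q\|_F^2$. For a level $\theta$, build a random sketch from independent standard Gaussian vectors $\bg_1,\bg_2,\dots$ as follows. Row $i$ is present if $\|\bp_i\|_2\ge\theta$. Its level $\alpha$ is determined by $\|\bp_i\|_2\le\alpha<2\|\bp_i\|_2$, and its signs are $\sign\langle\bg_l,\bp_i\rangle$ for $l=1,2,\dots,h\alpha^2/\theta^2$. Columns are treated in the same way, with the same Gaussian vectors. The cost is at most $8hS/\theta^2$.

For a present row and column,
\[
\Ex\widehat R_{ij}=\alpha\beta\cdot\frac2\pi\arcsin\frac{\bR_{ij}}{\|\bp_i\|_2\|\bq_j\|_2},\qquad\text{so}\qquad\frac2\pi|\bR_{ij}|\le|\Ex\widehat R_{ij}|\le4|\bR_{ij}| .
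\]
The number of signs averaged is $h\min\{\alpha,\beta\}^2/\theta^2\ge h\alpha^2\beta^2/\theta^2$. Hoeffding's inequality gives
\[
\Pr\big(|\widehat R_{ij}-\Ex\widehat R_{ij}|>\theta/8\big)\le2e^{-h/128}\le d^{-3}.
\]
If $|\bR_{ij}|\ge\theta$, then row $i$ and column $j$ are present. Since $\frac2\pi-\frac18>\frac12$, we then have $(i,j)\in\cH$ with probability at least $1-d^{-3}\ge1/2$. If $|\bR_{ij}|<\theta/16$, then $(i,j)\in\cH$ with probability at most $d^{-3}$.

Now take the expectation of \eqref{eq:sketch} over the Gaussian vectors. We use $d^{-3}|\Omega|\le2n/d^2$, and also $\log n\le(n\log d)/d$, which holds for $3\le d\le n$. This yields
\begin{equation}\label{eq:level}
\frac p4\,\#\{(i,j):|\bR_{ij}|\ge\theta\}\le\#\{(i,j)\in\Omega:|\bR_{ij}|\ge\theta/16\}+\frac{8hS}{\theta^2}+\cO\Big(\frac{n\log d}d\Big).
\end{equation}

\head{Summing over Levels.}
For $|z|\le1$, with both sums ranging over levels,
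\[
z^2\le4\sum_{\theta\le|z|}\theta^2+\frac4{d^2}\qquad\text{and}\qquad\sum_{\theta\le16|z|}\theta^2\le342z^2 .
\]
Multiply \eqref{eq:level} by $16\theta^2$ and sum over the $\cO(\log d)$ levels. Since $4pn^2/d^2=4n/d$, we obtain
\[
p\|\bR\|_F^2\le5472\,\|\cP_\Omega\bR\|_F^2+\cO(\log^2d)\,S+\cO\Big(\frac{n\log d}d\Big).
\]
Divide by $pn^2=dn\ge|\Omega|/2$. As $2\cdot5472\le2^{14}$,
\[
\frac1{n^2}\|\bR\|_F^2\le\frac{2^{14}}{|\Omega|}\|\cP_\Omega\bR\|_F^2+\cO\Big(\frac{\log^2d}d\Big)\frac Sn+\cO\Big(\frac{\log d}{d^2}\Big).
\]
This is Definition~\ref{def:mixing} with $\lambda=\cO((\log^2d)/d)$.\hfill$\square$

\section{Proof of Theorem~\ref{thm:lower}}\label{app:lower}
Suppose a $0/1$ matrix $\Z$ has more than $4\epsilon n$ ones in pairwise distinct rows and columns. Then no output recovers both $\Z$ and $\0$. Indeed, the two exceptional sets together contain at most $2\epsilon n$ rows and $2\epsilon n$ columns. So some one of $\Z$ lies outside both, and the output cannot be within $1/3$ of both $0$ and $1$ there.

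We have $9\epsilon n\le kr\le10\epsilon n\le n/2$. Let $\Z_0$ be block diagonal with $r$ all-ones blocks of size $k\times k$, and zero elsewhere. It has rank $r$, it has $kr\ge9\epsilon n$ ones in distinct rows and columns, and it has $rk^2\le100\epsilon^2n^2/r$ ones in total. By averaging over permutations of the rows and columns, some permuted copy $\Z$ of $\Z_0$ has at most $100\epsilon^2|\Omega|/r$ ones in $\Omega$.

\medskip\noindent\emph{Proof of (a).}
At most $4\epsilon n$ ones of $\Z$ lie in $\Omega$. Set the rows containing them to zero. The resulting matrix has rank at most $r$ and vanishes on $\Omega$. It still has at least $5\epsilon n$ ones in distinct rows and columns.

\medskip\noindent\emph{Proof of (b).}
The adversary changes the observed ones of $\Z$ to zeros. The observations are then those of the zero matrix.

\medskip\noindent\emph{Proof of (c).}
Let $\Omega$ be the complement of the $n/k$ diagonal blocks of size $k\times k$. It has $n-k$ positions in each row and column, and its indicator matrix has second singular value at most $k$. Since $k/(n-k)\le2k/n\le20\epsilon/r$, it is a $(20\epsilon/r)$-expander. The matrix $\Z_0$ vanishes on it.\hfill$\square$

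\end{document}
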